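\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{Const}[prop]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ham}{\mathbb{H}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\im}{Im}

\title[Mumford varieties and fundamental groups]{Mumford varieties with hyperbolic Schottky groups and a non-archimedean Taubes theorem in dimension sixteen}
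\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an algebraically closed, complete, non-trivially valued non-archimedean field of any characteristic and residue characteristic. We construct smooth proper $K$-analytic spaces which are locally isomorphic to projective space and are uniformized by closed surface groups and by lattices of hyperbolic buildings. We deduce that every finitely presented group is the fundamental group of a smooth proper Berkovich space of dimension $16$ over $K$. All groups already occur in a single commensurability class.

\bigskip

\noindent
MSC: Primary 14G22; Secondary 32P05, 14M25, 20F67, 57S30

\bigskip

\noindent
Keywords: Berkovich spaces, Mumford curves, uniformization, fundamental groups, proper affine actions, hyperbolic buildings
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

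The real-valued differential forms of Chambert-Loir and Ducros \cite{CLD} attach tropical Dolbeault cohomology groups $\HH^{p,q}(X)$ to a Berkovich space $X$. Jell and Wanner computed these groups for Mumford curves and proved Poincar\'e duality for them \cite{JW}. Their computation rests on two facts. A Mumford curve is locally isomorphic to $\PP^{1,\an}$, being the quotient of an open subset of $\PP^{1,\an}$ by a free group \cite{MumCurves}. Moreover, $\HH^{0,q}(X)$ is the singular cohomology of $X$ \cite{Jell}, which here is the cohomology of that free group.

In higher dimension, one therefore wants to know which groups can replace the free group and, more broadly, what topology a smooth proper Berkovich space of a given dimension can have. The classical uniformizations use lattices in tori \cite{MumAb} and lattices in $\mathrm{PGL}_n$ of a local field \cite{Mustafin}. Over the complex numbers, Taubes showed that every finitely presented group is the fundamental group of a compact complex threefold \cite{Taubes}. Our main result is a non-archimedean theorem of this kind, in which the dimension is again independent of the group.

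Throughout, $K$ is an algebraically closed field, complete with respect to a non-trivial non-archimedean absolute value. Homotopy notions refer to the topological space underlying a Berkovich space. We call two spaces \emph{commensurable} if they have a common finite \'etale cover.

\begin{thm}\label{thm1}
For every finitely presented group $G$ there is a connected smooth proper $K$-analytic space $X_G$ of dimension $16$ with $\pi_1(X_G)\simeq G$. The spaces $X_G$ can be chosen pairwise commensurable and homotopy equivalent to finite complexes of dimension $2$.
\end{thm}

Let us call a connected smooth proper $K$-analytic space of dimension $N$ a \emph{Mumford variety} if it is the quotient of an open subset $Y\supset\G_m^{N,\an}$ of a smooth torus embedding, locally of finite type, by a group acting freely and properly through monomial transformations. Such a space is locally isomorphic to $\PP^{N,\an}$. Theorem \ref{thm1} is derived from the second of the following examples.

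\begin{thm}\label{thm2}
Over $K$ there exist Mumford varieties with strictly semistable reduction
\begin{enumerate}
\item of dimension $7$, homotopy equivalent to a closed hyperbolic surface;
\item of dimension $15$, homotopy equivalent to a compact quotient of a two-dimensional right-angled hyperbolic building in which the complete bipartite graph $K_{4,4}$ occurs as a link.
\end{enumerate}
\end{thm}

These spaces are aspherical, so their groups $\HH^{0,q}$ are the real cohomology groups of a hyperbolic group of cohomological dimension two. The tropical statement behind them is the following.

\begin{thm}\label{thm3}
There is a cocompact lattice $\Gamma$ of such a building which acts properly on $\R^{15}$ through $\GL_{15}(\Z)\ltimes\Z^{15}$ and preserves a locally finite decomposition of $\R^{15}$ into rational polyhedra with finitely many orbits.
\end{thm}

We outline the method. Mumford's construction turns an action as in Theorem \ref{thm3} into a proper analytic space, the unbounded polyhedra providing the boundary divisors. The difficulty is to make the action proper, integral and polyhedral at once. We show that it is proper and polyhedral if, along every geodesic of the group, there is exactly one neutral direction and the action drifts forward in that direction (Proposition \ref{criterion}). For a reflection group of the hyperbolic plane, we produce the drift from an automorphic form of weight three (Proposition \ref{drift}). We then rotate the plane about two perpendicular lines by integral matrices of order four, and a computation with quaternions shows that the resulting sheets are transverse (Lemma \ref{transverse}). Finally, $K_{4,4}$ has the complete graph $K_5$ as a minor, and this lets us encode every triangulated $4$-manifold in a quotient of the building.

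Section \ref{s2} contains the preliminaries on torus embeddings and on families of norms. The criterion is proved in Section \ref{s3}. In Section \ref{s4} we construct the actions and prove Theorems \ref{thm2} and \ref{thm3}, and in Section \ref{s5} we prove Theorem \ref{thm1}.

\subsection*{Related work}
The cohomological results of \cite{JW} were extended to all curves by Jell \cite{JellCurves}; for higher dimension see Liu \cite{Liu} and Mikami \cite{Mikami}. We do not settle finite dimensionality or Poincar\'e duality in higher dimension. Our construction also says nothing about smooth \emph{projective} varieties, and we do not expect $16$ to be optimal. For projective normal crossing varieties, without any smoothability requirement, Kapovich and Koll\'ar realized all finitely presented groups \cite{KK}.

Proper affine actions of free groups are due to Margulis \cite{Margulis}, and polyhedral fundamental domains for them to Drumm \cite{Drumm}. Our drift is a form of the Margulis invariant, whose relation to properness is studied in \cite{GLM,GT}. Danciger, Gu\'eritaud and Kassel constructed proper affine actions of all right-angled Coxeter groups \cite{DGK}; in general these have neutral spaces of large dimension, which our criterion does not allow. The domain we add at infinity is modelled on those of Guichard and Wienhard \cite{GW}, and the transverse $3$-sphere which we deform in Lemma \ref{transverse} is of the kind studied in \cite{ER}. The idea of obtaining all groups from the orbifold covers of one space is due to Panov and Petrunin \cite{PP}.

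\section{Preliminaries}\label{s2}

This section explains how integral affine actions yield proper analytic spaces, and collects the linear algebra needed to recognize suitable actions.

\subsection{Affine actions and torus embeddings}

Let $V=\R^N$ and $\hat V=V\oplus\R$, and let $h$ be the last coordinate. We view affine transformations as linear automorphisms of $\hat V$ preserving $h$. They act on $\Aff=\{h=1\}$ and on its compactification
\[
\bar\Aff=\{y\in\hat V\setminus\{0\}\mid h(y)\geq0\}/\R_{>0}.
\]

\begin{defn}
An affine action of a discrete group $\Gamma$ is \emph{of Schottky type} if $\Gamma$ acts properly and cocompactly on an invariant open subset $\Omega\subset\bar\Aff$ containing $\Aff$. It is \emph{integral} if it preserves $\Z^{N+1}$.
\end{defn}

\begin{prop}\label{mumford}
Let a residually finite group $\Gamma$ have an integral action of Schottky type. Then $\Aff$ has an invariant locally finite decomposition into rational polyhedra with finitely many orbits. Moreover, $\Gamma$ acts properly by monomial transformations on an open subset $Y\supset\G_m^{N,\an}$ of a smooth torus embedding, and the following hold.
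\begin{enumerate}
\item There is a torsion-free normal subgroup $\Gamma_0$ of finite index such that, for each $\Gamma_1\subset\Gamma_0$ of finite index, $Y/\Gamma_1$ is a Mumford variety with strictly semistable reduction.
\item If $\Gamma$ acts on a connected smooth proper formal $K^\circ$-scheme $\mathcal Z$, then $Y\times\mathcal Z_\eta$ is $\Gamma$-equivariantly homotopy equivalent to $\Aff$.
\end{enumerate}
\end{prop}

\begin{proof}
We identify cones with their images in $\bar\Aff$. By cocompactness, $\Omega$ is covered by the translates of finitely many strictly convex rational polyhedral cones $C_1,\dots,C_r\subset\Omega$, and this cover is locally finite. Choose $\Gamma_0$ normal of finite index such that for $1\neq\gamma\in\Gamma_0$ the cones $C_i$ and $\gamma C_i$ are not joined by a chain of at most four translates. Then $\Gamma_0$ acts freely on $\Aff$, so it is torsion-free. After enlarging the list, the $\Gamma_0$-translates of the $C_i$ cover $\Omega$.

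Suppose that $\Phi_i$ is a $\Gamma_0$-invariant rational simplicial fan with finitely many orbits and support $\Gamma_0(C_1\cup\dots\cup C_i)$, each of whose cones lies in a translate of some $C_j$. Let $\Phi'$ be the finite subfan generated by the cones meeting $C_{i+1}$. Triangulate $|\Phi'|\cup C_{i+1}$ compatibly with $\Phi'$ and $C_{i+1}$. The $\Gamma_0$-translates of this set are disjoint, so we can transport the triangulation and extend it to the other cones of $\Phi_i$ by coning. This gives $\Phi_{i+1}$. The common refinement of the finitely many $\Gamma$-translates of $\Phi_r$ is a $\Gamma$-invariant locally finite fan $\Phi$ with support $\Omega$. Its trace on $\Aff$ is the required decomposition.

After barycentric subdivisions, $\Phi/\Gamma$ is a finite conical complex with integral structure, to which the subdivision theorems of \cite[Chapters II and III]{KKMS} apply. We first make all cones unimodular. Each cone is then, with its lattice, the product of its face in $\{h=0\}$ and the face spanned by its other rays. Next we apply the semistable subdivision theorem to the complex formed by the latter faces. Thus, after replacing $\Z^{N+1}$ by an invariant sublattice $\Z^N\oplus e\Z$, all cones are unimodular and $h/e$ takes the value $0$ or $1$ on their primitive generators.

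The function $h/e$ defines a $\Gamma$-invariant morphism from the torus embedding of $\Phi$ over $\Z$ to the affine line. Pull it back along some $q\in K^\circ$ with $0<|q|<1$ and complete. We get a strictly semistable formal scheme $\mathcal Y$ with a $\Gamma$-action. The components of its special fibre are the toric varieties of the stars of the vertices in $\Aff$, hence proper. As in \cite{MumAb}, the choice of $\Gamma_0$ ensures that $\mathcal Y/\Gamma_1$ is a formal scheme locally isomorphic to $\mathcal Y$. Its special fibre is a finite union of proper components, so its generic fibre is proper \cite{Temkin}. In particular, $Y=\mathcal Y_\eta$ has no boundary and is therefore open in the analytified torus embedding. It contains $\G_m^{N,\an}$ because $\Aff\subset\Omega$. This proves (1).

By \cite[Theorems 5.2 and 5.4]{Berkovich}, the generic fibre of $\mathcal Y\times\mathcal Z$ deformation retracts onto the dual complex of its special fibre, compatibly with automorphisms. This complex is the union of the bounded polyhedra in $\Aff$. Every polyhedron is the product of a simplex and an orthant, and shrinking the orthants retracts $\Aff$ equivariantly onto the same union.
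\end{proof}

\subsection{Norms along a line}

Let $F$ be a real vector space which either has even dimension or carries a quadratic form of signature $(d+1,d)$. A \emph{family of norms} on $F$ consists of Euclidean norms $|\cdot|_t$, $t\in\R$, with $|\cdot|_t\leq C|\cdot|_{t'}$ for $|t-t'|\leq1$. In the odd case we also require that for each $t$ there is an orthonormal basis for the form in which $|\cdot|_t$ is within a factor $C$ of the standard norm.

\begin{defn}
A subspace $L$ is \emph{forward contracted} if $|y|_{t'}\leq Ce^{-\lambda(t'-t)}|y|_t$ for $y\in L$ and $t\leq t'$, where $\lambda>0$. Reversing time defines \emph{backward contracted}. The family is \emph{hyperbolic} if there are a forward contracted subspace $L^+$ and a backward contracted subspace $L^-$, both of dimension $\lfloor\dim F/2\rfloor$.
\end{defn}

In this subsection, all implied constants and all new rates of contraction depend only on $C$, $\lambda$ and the dimensions.

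The angle between $L^+$ and $L^-$ is bounded below at all times, since a vector close to both would both shrink and grow over a bounded time. In the even case, $F=L^+\oplus L^-$. In the odd case, $L^\pm$ are maximal isotropic, because the form is bounded by each norm. Hence $F=L^+\oplus L^-\oplus\R\nu$, where $\nu$ is orthogonal to $L^\pm$ and $\ip\nu\nu=1$. In both cases the projections are bounded, and $|\nu|_t\asymp1$.

We fix the sign of the \emph{neutral vector} $\nu$ as follows. The group $\SO(d+1,d)$ acts transitively on the maximal isotropic subspaces $L$, and the stabilizer of $L$ acts trivially on the line $L^\perp/L$. So there are two equivariant choices of a unit vector in $L^\perp/L$, both continuous in $L$. We call such a choice a \emph{sign convention} and require $\nu$ to represent the chosen vector for $L=L^+$.

The next lemma is a standard property of exponential dichotomies (cf.~\cite{Coppel}).

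\begin{lem}\label{localglobal}
There is $T_0=T_0(C,\lambda,\dim F)$ with the following property. If a family agrees on every interval of length $T_0$ with some hyperbolic family with constants $(C,\lambda)$, then it is hyperbolic.
\end{lem}

\begin{proof}
Multiply all norms by $e^{\lambda t/2}$. Each comparison family now splits, with bounded projections, into the forward contracted space $L^+$ and a backward contracted complement. So for $n$ large it satisfies $\max(|y|_{t-n},|y|_{t+n})\geq2|y|_t$ for all $y$, and $|y|_{t+n}\leq|y|_t$ on $L^+$. Put $T_0=2n$. The given family then satisfies the first inequality, and for each $t$ it satisfies the second on some subspace $L_t$ of the required dimension. By induction, $|y|_{t-(k+1)n}\geq2|y|_{t-kn}$ for $y\in L_t$ and all $k\geq0$. Hence any limit point of $L_{kn}$ for $k\to\infty$ is forward contracted, also for the original norms. The backward case is symmetric.
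\end{proof}

Now let $V_0\subset V\subset\hat V$, where $V_0$ has a form of signature $(d+1,d)$ and $S=V/V_0$ has even dimension. We call a family of norms on $\hat V$ \emph{adapted} if the induced families on $V_0$ and $S$ are hyperbolic and the induced norms on $\hat V/V$ are within a factor $C$ of $|h|$.

\begin{lem}\label{normalform}
Consider an adapted family, with neutral vector $\nu\in V_0$.
\begin{enumerate}
\item The spaces $L^\pm=\{y\in V\mid |y|_t\to0\text{ for }t\to\pm\infty\}$ have dimension $(N-1)/2$ and are forward resp.~backward contracted. There are $y_0\in\Aff$ and a function $m\colon\R\to\R$, called the \emph{drift}, with $m(0)=0$ and
\begin{equation}\label{eqnorm}
|y^++y^-+s\nu+hy_0|_t\asymp|y^+|_t+|y^-|_t+|s-hm(t)|+|h|
\end{equation}
for $y^\pm\in L^\pm$ and $s,h\in\R$.
\item If a second adapted family, with drift $m'$, is within a factor $C$ of the first on $[t_1,t_2]$, then $m(t_2)-m(t_1)=m'(t_2)-m'(t_1)+O(1)$.
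\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ lie in the forward contracted subspace of $S$. For $l\in\Z$ choose a lift $w_l\in V$ with $|w_l|_l=|w|_l$, and decompose $w_{l+1}-w_l=e_l^++e_l^-+e_l^0$ in $V_0$. For $l\geq k$ we have
\[
\tilde w:=w_k+\sum_{j\geq k}(e_j^-+e_j^0)=w_l+\sum_{j\geq l}(e_j^-+e_j^0)-\sum_{k\leq j<l}e_j^+ ,
\]
so $|\tilde w|_l\ll(l-k+1)e^{-\lambda(l-k)}|w|_k$. It follows that $L^+$ is an extension of the contracted subspaces of $S$ and $V_0$ and is itself contracted. The same holds for $L^-$. Since the lifts are bounded at time $k$, the decomposition $V=L^+\oplus L^-\oplus\R\nu$ has bounded projections.

Choose $p_k\in\Aff$ with $|p_k|_k\ll1$, and let $f_k^\pm$ be the $L^\pm$-components of $p_{k+1}-p_k$. The point $p_k-\sum_{l<k}f_l^++\sum_{l\geq k}f_l^-$ is bounded at time $k$, and these points differ by multiples of $\nu$. Write them as $y_0+m(k)\nu$ and put $m(t)=m(\lfloor t\rfloor)$. This gives \eqref{eqnorm}, and $|m(t')-m(t)|\ll1+|t'-t|$.

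For (2), we may thus assume that $T=t_2-t_1$ is large. Write $\nu'=y^++y^-+s\nu$ in $V_0$. Since $\nu'$ is bounded on $[t_1,t_2]$, we get $1-s^2=2\ip{y^+}{y^-}=O(e^{-\lambda T})$. At the midpoint of the interval, the contracted subspaces of $V_0$ for the two families are $O(e^{-\lambda T/2})$-close, so $s>0$ by the sign convention. Applying \eqref{eqnorm} to the bounded vectors $y_0'+m'(t)\nu'$ shows that $sm'-m$ is constant up to $O(1)$ on the interval. As $s=1+O(e^{-\lambda T})$, the claim follows.
\end{proof}

\section{A criterion for actions of Schottky type}\label{s3}

In this section we show that forward drift along all geodesics produces a cocompact domain of discontinuity in $\bar\Aff$.

Let $\Gamma$ act properly and cocompactly by isometries on a proper, geodesically complete $\mathrm{CAT}(-1)$ space $\Sigma$ with base point $o$. Let $\Gamma$ act affinely, preserving $V_0$ and acting on it through $\SO(d+1,d)$. Choose Euclidean norms $|\cdot|_z$ on $\hat V$, continuous in $z\in\Sigma$, with $|\gamma y|_{\gamma z}=|y|_z$. Every geodesic line $c$ yields a family $|\cdot|_t=|\cdot|_{c(t)}$.

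\begin{defn}
The action is \emph{positive} if these families are adapted with uniform constants and there are $\delta,C>0$ such that $m(t')-m(t)\geq\delta(t'-t)-C$ for all geodesic lines and all $t\leq t'$.
\end{defn}

By Lemma \ref{normalform}(2), this does not depend on the norms.

\begin{prop}\label{criterion}
A positive action is of Schottky type.
\end{prop}

\begin{proof}
For $\xi\in\partial\Sigma$ choose a line $c$ with $c(\infty)=\xi$, and let $\Lambda_\xi\subset\bar\Aff\setminus\Aff$ be the set of rays in $L^++\R_{\geq0}\nu$. It depends only on $\xi$ and is equivariant. It varies continuously with $\xi$, because limits of uniformly contracted subspaces are contracted. Positivity for both orientations of $c$ forces the neutral vector of the reversed line to be $-\nu$. Hence $\Lambda_{c(-\infty)}$ consists of the rays in $L^--\R_{\geq0}\nu$, and the $\Lambda_\xi$ are pairwise disjoint. Their union $\Lambda$ is compact. We put $\Omega=\bar\Aff\setminus\Lambda$.

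We claim that
\begin{equation}\label{conv}
\gamma_ko\to\xi,\ \ \gamma_k^{-1}o\to\eta,\ \ y_k\to y,\ \ \gamma_k^{-1}y_k\to y'
\ \ \Longrightarrow\ \ y\in\Lambda_\xi\text{ or }y'\in\Lambda_\eta
\end{equation}
for $\xi,\eta\in\partial\Sigma$ and $y_k\in\bar\Aff$. Extend $[o,\gamma_ko]$ to a line with $c(0)=o$ and $c(T)=\gamma_ko$, and represent $y_k$ by $x=y^++y^-+s\nu+hy_0$ with $h\geq0$. Put $s'=s-hm(T)$. If the conclusion fails, there is $\varepsilon>0$ such that for large $k$
\[
\max(|y^-|_0,h,-s)\geq\varepsilon|x|_0\qquad\text{and}\qquad\max(|y^+|_T,h,s')\geq\varepsilon|x|_T .
\]
By symmetry we may assume $|x|_0\leq|x|_T$. Then $|y^+|_T=o(|x|_T)$. Also $h=o(|x|_T)$, because $hm(T)=s-s'\ll|x|_T$ and $m(T)\to\infty$. Thus $s\geq s'\geq\varepsilon|x|_T$. This gives $|x|_0\asymp|x|_T$, hence $|y^-|_0=o(|x|_0)$ and $h=o(|x|_0)$. Since $s>0$, the first inequality is violated. This proves \eqref{conv}, which implies that $\Gamma$ acts properly on $\Omega$.

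For cocompactness, it suffices to find $\varepsilon>0$ such that no orbit in $\Omega$ lies in the $\varepsilon$-neighbourhood of $\Lambda$. Suppose the orbit of $y\in\Omega$ does. For each $\gamma$ choose $\xi(\gamma)$ such that $\gamma^{-1}y$ is $\varepsilon$-close to $\Lambda_{\gamma^{-1}\xi(\gamma)}$. Let $\Gamma o$ be $D$-dense and fix $T$ large in terms of $D$. Starting with $\gamma_0=1$, write $z_k=\gamma_ko$ and $\xi_k=\xi(\gamma_k)$, and choose $\gamma_{k+1}$ such that $z_{k+1}$ is within $D$ of the point at distance $T$ on the ray $[z_k,\xi_k)$.

The elements $\gamma_k^{-1}\gamma_{k+1}$ lie in a finite set. The $\Lambda_\xi$ are disjoint and vary continuously, so for small $\varepsilon$ the points $\gamma_{k+1}^{-1}\xi_k$ and $\gamma_{k+1}^{-1}\xi_{k+1}$ are as close as we like. We obtain the bounds $(z_k|\xi_{k+1})_{z_{k+1}}\leq D+1$ and $(z_k|z_{k+2})_{z_{k+1}}\leq2D+1$ on Gromov products. By the usual estimate for broken geodesics with long segments, $d(o,z_k)\to\infty$ and $(o|\xi_k)_{z_k}\leq D'$, where $D'$ depends only on $D$.

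Pass to a subsequence with $\gamma_k^{-1}o\to\eta$, $\gamma_k^{-1}\xi_k\to\xi'$ and $\gamma_k^{-1}y\to y'$. Then $(\eta|\xi')_o\leq D'$, so the distance between $\Lambda_\eta$ and $\Lambda_{\xi'}$ is at least some $\varepsilon_0>0$ independent of $\varepsilon$. But $y'\in\Lambda_\eta$ by \eqref{conv}, and $y'$ is within $\varepsilon$ of $\Lambda_{\xi'}$. This is impossible for $\varepsilon<\varepsilon_0$.
\end{proof}

\section{Integral affine actions of hyperbolic groups}\label{s4}

We now construct positive integral actions, first for a reflection group of the hyperbolic plane and then for a lattice of a building.

\subsection{Two right-angled decagons}

Equip $E=\C\oplus\R$ and $U=\C\oplus\C$ with the real quadratic form $|u|^2-3|v|^2$ and the lattices $\Z[i]\oplus\Z$ and $\Z[i]^2$. The negative lines in $E$ form the hyperbolic plane $\Hyp$, with base point $o=\R(0,1)$. We identify the ideal point $\R(\sqrt3x,1)$ with $x\in S^1\subset\C$. The unit vectors
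\[
(-i,0),\quad(2,1),\quad(3+2i,2),\quad(2+3i,2),\quad(2i,1),\quad(-1,0)
\]
are the outer normals of a compact right-angled hexagon. It lies in the quadrant $\Hyp^+$ between the rays from $o$ to $1$ and to $i$. Let $\ell_1$ and $\ell_2$ be the lines containing these rays.

For a unit vector $n=(p,r)\in E$, let $\sigma_n$ be the reflection in $n$, and put
\[
\kappa_n(u,v)=(-p\bar u+3r\bar v,\ -r\bar u+\bar p\bar v)\qquad\text{on }U.
\]
The $\kappa_n$ are antilinear isometries with $\kappa_n\kappa_{n'}+\kappa_{n'}\kappa_n=2\ip n{n'}$. This is the spin representation. It identifies $\Hyp$ with the set of negative complex lines in $U$, in such a way that $\kappa_n$ induces $\sigma_n$ and $x\in S^1$ corresponds to $\C(\sqrt3x,1)$. We let the reflection group of the hexagon act on $E$ by the maps $-\sigma_n$. On $U$ we let it act by $\kappa_n$ for $n=(1,0),(2,1),(2+3i,2)$ and by $i\kappa_n$ for $n=(i,0),(3+2i,2),(2i,1)$. Adjacent generators then commute. Both actions are integral and have determinant $1$.

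Let $P$ be the convex right-angled decagon obtained by attaching a second hexagon along the side with normal $(3+2i,2)$, and a third along the opposite side of the second. Let $P'$ be the decagon obtained by attaching hexagons along the sides with normals $(2,1)$ and $(2i,1)$. The two sides of $P'$ at $o$ are twice as long as those of $P$. Let $W$ be the reflection group of $P$. Matching the sides of $P$ and $P'$, starting from those on $\ell_1$ and $\ell_2$, identifies $W$ with the reflection group of $P'$. We write $E$ and $U$ for the representations of $W$ given by $P$, and $U'$ for the space $U$ with the action given by $P'$.

Let $f\colon S^1\to S^1$ be the equivariant boundary homeomorphism from the first action on $\Hyp$ to the second. It preserves the orientation and fixes $\pm1$ and $\pm i$. Along the geodesics of $\Hyp$, equivariant norms on $E$, $U$ and $U'$ form uniformly hyperbolic families; for $U'$ this follows from the stability of quasi-geodesics. For a geodesic ending at $x$, the forward contracted subspaces are $\R(\sqrt3x,1)$, $\C(\sqrt3x,1)$ and $\C(\sqrt3f(x),1)$, respectively.

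For $b=1,2$, let $r_b\in W$ be the reflection in $\ell_b$, and let $s_b$ be the reflection in the side of $P$ which meets $\ell_b$ perpendicularly away from $o$.

\subsection{A positive action of the decagon group}

\begin{prop}\label{drift}
For one of the sign conventions, $W$ has a positive integral affine action on $E\oplus U$ with $V_0=E$ and $S=U$ as above. It can be chosen such that $r_1,r_2$ act by the direct sum representation, and $s_b$ acts by the direct sum representation followed by translation by a vector of $E$ fixed by $r_b$.
\end{prop}

\begin{proof}
\emph{Step 1: notation.} Let $\mathfrak g=\mathfrak{su}(U)$, with the form $(\,,)$ given by $J^2=(J,J)/4$. As a representation of $W$ it is isomorphic to $E$, and we identify the two. Define an equivariant antisymmetric bracket $U\times U\to\mathfrak g$ by $([w,w'],J)=\ip{Jw}{w'}$. Up to a scalar, these data are defined over $\Q$.

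For $z\in\Hyp$ let $I(z)$ be the involution of $U$ which is $-1$ on the negative line $z$ and $+1$ on its orthogonal complement, and put $|w|^2=\ip{Iw}w$. For a tangent vector $X$, let $\theta_X\in\mathfrak g$ be the infinitesimal translation with velocity $X$. It anticommutes with $I$, and $dI(X)=2\theta_XI$. For an oriented orthonormal frame $X,Y$, the elements $\theta_X,\theta_Y$ anticommute and have square $1/4$. The element $\Theta=2\theta_X\theta_Y$ depends only on $z$, and
\[
(\Theta,\Theta)=-1,\qquad d\theta(X,Y)=2\Theta,\qquad d\Theta(X)=\theta_Y,\qquad d\Theta(Y)=-\theta_X .
\]

\emph{Step 2: a closed form.} Each generator of $W$ has a $2$-dimensional $(-1)$-eigenspace on $U$, and each commutation relation imposes one condition on a cocycle. Hence $\dim\HH^1(W,U)\geq20-10-4=6$. For $W'=\langle r_1,r_2,s_1,s_2\rangle$ we have $\dim\HH^1(W',U)\leq2$: a cocycle can be made to vanish on the finite group $\langle r_1,r_2\rangle$, and its value on $s_b$ then lies in the line where $r_b=1$ and $s_b=-1$.

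Apply the Eichler--Shimura isomorphism in weight $3$ \cite[Theorem 8.4]{Shimura} to a torsion-free normal subgroup of finite index acting through $\mathrm{SU}(U)$, and take invariants. It identifies $\HH^1(W,U)$ with the direct sum, over $\eta=\pm1$, of the spaces of equivariant closed $U$-valued $1$-forms $\omega$ on $\Hyp$ with $I\omega=\eta\omega$. One summand has dimension at least $3$. So there is such an $\omega\neq0$ whose class vanishes on $W'$.

Differentiating $I\omega=\eta\omega$ gives $\theta_X\omega(Y)=\theta_Y\omega(X)$, that is, $\omega(Y)=2\Theta\omega(X)$. Therefore
\[
2[\omega(X),\omega(Y)]=-\eta|\omega(X)|^2\,\Theta .
\]
Let $F$ be the $W$-invariant solution of $2F-\Delta F=\eta|\omega(X)|^2$. By the strong maximum principle, $\eta F>0$ everywhere. The $\mathfrak g$-valued form $\beta=F\theta-\Theta\,{*dF}$ is equivariant, and the formulas of Step 1 give $d\beta(X,Y)=(2F-\Delta F)\Theta$. Consequently, the system
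\begin{equation}\label{system}
dw=\omega,\qquad dv=[w,\omega]+\beta
\end{equation}
for functions $(v,w)\colon\Hyp\to\mathfrak g\oplus U$ is integrable.

If $(v,w)$ is one solution, all solutions are $(v+[w_1,w]+v_1,\,w+w_1)$ with constant $v_1,w_1$. So they form an affine space $\Aff$ of dimension $7$. The group $W$ acts on it by
\begin{equation}\label{action}
(v_1,w_1)\mapsto(\gamma v_1+[\gamma w_1,w_\gamma]+v_\gamma,\ \gamma w_1+w_\gamma),
\end{equation}
where $(w_\gamma)$ is a cocycle representing $\pm\omega$. We choose $w$ so that $w_\gamma=0$ on $W'$.

\emph{Step 3: positivity.} Evaluating solutions at $z$ defines equivariant norms $|\cdot|_z$ on $\hat V$. Let $c$ be a geodesic. The element $J=\theta_{\dot c}$ is constant and, up to sign, it is the neutral vector. Restrict to $c$ the solution $(v,w)$ given by the point $y_0$ of Lemma \ref{normalform}. By \eqref{eqnorm}, $|w|$ is bounded and the drift equals $\pm(v,J)$ up to a bounded function. Since $JI$ is symmetric and $I\dot w=\eta\dot w$, we have
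\[
\tfrac d{dt}\ip{JIw}w=\tfrac12|w|^2-2\eta\ip{Jw}{\dot w}.
\]
Together with \eqref{system}, this gives
\[
\eta\,\tfrac d{dt}(v,J)=\eta\ip{Jw}{\dot w}+\eta F=\tfrac14|w|^2+\eta F-\tfrac12\,\tfrac d{dt}\ip{JIw}w .
\]
The last term has bounded integrals and $\eta F$ has a positive minimum. So the action is positive for one of the two sign conventions.

\emph{Step 4: integrality.} Positivity persists if $(v_\gamma,w_\gamma)$ is changed slightly on the generators. Indeed, choose norms depending continuously on the action. The constants in Lemma \ref{normalform} stay bounded. Fix $T$ large. For nearby actions, the norms along all segments of length $T$ starting in $P$ differ by a factor at most $2$. By Lemma \ref{normalform}(2), the drift over every segment of length $T$ is still at least $1$.

Now approximate $(w_\gamma)$ by a rational cocycle vanishing on $W'$. The condition that \eqref{action} is an action is a linear system for $(v_\gamma)$ with a fixed rational matrix and a right hand side quadratic in $(w_\gamma)$. It is solvable, as its obstruction lies in $\HH^2(W,E)$, which vanishes by Poincar\'e duality for a surface subgroup. So there is a nearby rational solution. After conjugating by a rational translation in $E$, the cocycle $(v_\gamma)|_{W'}$ vanishes on $\langle r_1,r_2\rangle$. Then $v_{s_b}$ is fixed by $r_b$, because $r_b$ commutes with $s_b$. Finally, conjugation by the scalars $(D^2,D)$ on $E\oplus U$, for a suitable integer $D$, clears all denominators.
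\end{proof}

\subsection{Rotating the plane}

Let $\Ham=\C\oplus\C j$ be the quaternions, with basis $1,i,j,k$. Put
\[
V_0=\Ham\oplus\im\Ham=Ei\oplus U'j,\qquad S=\Ham\oplus\Ham=U\oplus Uj,\qquad V=V_0\oplus S .
\]
Thus $\dim V=15$, and $|u|^2-3|v|^2$ has signature $(4,3)$ on $V_0$. Let $W$ act on $Ei\oplus U$ as in Proposition \ref{drift}, and linearly on $U'j$ and $Uj$. This action is integral, and it is positive for one sign convention on $V_0$, which we fix.

An element $g\in\SO(\Ham)$ has the form $g(u)=q_1uq_2^{-1}$ with unit quaternions $q_1,q_2$. Put $g'(v)=g(1)^{-1}g(v)=q_2vq_2^{-1}$, so that $g(xv)=g(x)g'(v)$, and let $g$ act on $V_0$ and on $S$ by $(u,v)\mapsto(g(u),g'(v))$. Define commuting rotations of order four by
\[
a_1\colon(1,i,j,k)\mapsto(1,k,j,-i),\qquad a_2\colon(1,i,j,k)\mapsto(j,i,-1,k),
\]
and put $A=\langle a_1,a_2\rangle\simeq(\Z/4)^2$. It acts on $V$ by integral matrices.

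\begin{lem}\label{commute}
For $b=1,2$ we have $a_b^2=r_b$, and $a_b$ commutes with $s_b$.
\end{lem}

\begin{proof}
The map $a_1^2$ is $(u,v)\mapsto(\bar u,\bar v)$ on each copy of $U$ and $(u,v)\mapsto(-\bar u,-v)$ on $E$. For $a_2^2$ the formulas are $(-\bar u,\bar v)$ and $(\bar u,-v)$. These are the actions of $r_1$ and $r_2$.

For a unit quaternion $x$, put $B_x(u,v)=(2u+3xv,\ \bar xu+2v)$ on $S$. On $V_0$, define $B_x$ by the same formula on $x\im\Ham\oplus\im\Ham$ and as the identity on $\R(x,0)$. Then $gB_xg^{-1}=B_{g(x)}$. Let $t_1=s_1r_2$ and $t_2=s_2r_1$, and let $x=1$ resp.~$x=i$. On $U$ we have $\kappa_{(2,1)}\kappa_{(1,0)}=B_1$ and $(i\kappa_{(2i,1)})(i\kappa_{(i,0)})=B_i$. So the linear part of $t_b$ is $B_x$ on $S$. It is $B_x^2$ on $U'j$ by the choice of $P'$, and on $Ei$ it is $\sigma_{(2x,1)}\sigma_{(x,0)}$, which is $B_x^2$ as well. The translation part of $t_b$ lies in the line of $Ei$ fixed by $r_b$, which is $\R(x,0)$. Since $a_b(x)=x$, the element $a_b$ commutes with $t_b$, hence with $s_b$.
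\end{proof}

By the lemma, we can choose continuous $W$-equivariant norms $|\cdot|_z$ on $\hat V$, $z\in\Hyp$, which are $a_b$-invariant along $\ell_b$. Let $\Sigma_\infty$ be the quotient of $A\times\Hyp^+$ by $(g,z)\sim(ga_b,z)$ for $z\in\ell_b$. It consists of $16$ quadrants, and its link at $o$ is $K_{4,4}$ with edges of length $\pi/2$. So $\Sigma_\infty$ is a geodesically complete $\mathrm{CAT}(-1)$ space. It contains $\Hyp$, and the norms extend $A$-equivariantly to it.

An ideal point of $\Sigma_\infty$ has the form $\xi=g(x)\in\Ham$ with $g\in A$ and $x$ on the arc from $1$ to $i$. The subspaces contracted along the ray $[o,\xi)$ are
\[
L_S(\xi)=\{(\sqrt3\xi v,v)\mid v\in\Ham\},\qquad L_0(\xi)=g\big(\R(\sqrt3x,1)i\oplus\C(\sqrt3f(x),1)j\big).
\]

\begin{lem}\label{transverse}
If $\xi\neq\tilde\xi$, then $L_S(\xi)\cap L_S(\tilde\xi)=0$ and $L_0(\xi)\cap L_0(\tilde\xi)=0$.
\end{lem}

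\begin{proof}
The first claim is clear. Write $x=e^{i(\alpha+\beta)}$ and $f(x)=e^{i(\alpha-\beta)}$ with $\alpha\pm\beta\in[0,\pi/2]$. Then
\[
L_0(g(x))=\{(\sqrt3\,pvq,v)\mid v\in\im\Ham\},\qquad p=g(e^{i\alpha}),\quad q=g'(e^{i\beta}).
\]
Since $f$ is strictly increasing, $|\beta-\tilde\beta|<|\alpha-\tilde\alpha|$ whenever $x\neq\tilde x$. Comparing with the endpoints of the arc, where $\beta=0$, we get $|\beta|<\alpha$ unless $x=1$, and $|\beta|<\pi/2-\alpha$ unless $x=i$.

If $pvq=\tilde pv\tilde q$ with $v\neq0$, then $\tilde p^{-1}p$ is conjugate to $\tilde qq^{-1}$, so $\ip p{\tilde p}=\ip q{\tilde q}$. We show that $\ip p{\tilde p}<\ip q{\tilde q}$. We may assume $\xi=x$ and $\tilde\xi=g(\tilde x)$. Put $c=\ip1{g(1)}$, $c'=\ip i{g(i)}$ and $c''=\ip i{g'(i)}$, all in $\{0,\pm1\}$. Then
\begin{align*}
\ip p{\tilde p}&=c\cos\alpha\cos\tilde\alpha+c'\sin\alpha\sin\tilde\alpha,\\
\ip q{\tilde q}&=\cos\beta\cos\tilde\beta+c''\sin\beta\sin\tilde\beta .
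\end{align*}
If $c=c'=1$, then $g=1$ and the claim is $\cos(\alpha-\tilde\alpha)<\cos(\beta-\tilde\beta)$. If $c=1$ and $c'\leq0$, then $c''=c'$, and the inequality holds term by term. It is strict in the first term, since $\alpha=\tilde\alpha=0$ would mean $\xi=\tilde\xi$. If $c'=1$ and $c\leq0$, then $c''=c$, and the same argument applies with $\pi/2-\alpha$ and $\pi/2-\tilde\alpha$. If $c,c'\leq0$, then $\ip p{\tilde p}\leq0<\ip q{\tilde q}$, because $|\beta|,|\tilde\beta|<\pi/4$.
\end{proof}

\begin{lem}\label{model}
The families of norms along the geodesic lines of $\Sigma_\infty$ are adapted with uniform constants. Each such line is a union of at most three pieces, each contained in a quadrant.
\end{lem}

\begin{proof}
A line either passes through $o$ or projects to a path of length at most $\pi$ in the link. This gives the second claim.

First consider the lines within a fixed distance of $o$. Their pairs of endpoints $(\xi^+,\xi^-)$ lie in a compact set of distinct pairs, and each line is at bounded distance from $(\xi^-,o]\cup[o,\xi^+)$. The ray $[o,\xi^-)$ is part of a line in a translate of $\Hyp$, which gives a splitting $V_0=L_0(\xi^-)\oplus\R\nu\oplus L'$ with $L'$ expanded towards $\xi^-$. An isotropic vector in $L_0(\xi^-)\oplus\R\nu$ lies in $L_0(\xi^-)$. So by Lemma \ref{transverse} and compactness, the norm of any vector of $L_0(\xi^+)$ is comparable to that of its $L'$-component at $o$, and hence along the whole ray $[o,\xi^-)$. Thus $L_0(\xi^+)$ is uniformly forward contracted along the whole line. The same argument applies to $L_0(\xi^-)$ and to $S$.

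A segment in $\Hyp^+$ joining its two sides passes within distance $\log(1+\sqrt2)<1$ of $o$. So a line at distance more than $1$ from $o$ either lies in one quadrant, and there is nothing to prove, or lies in two quadrants and crosses their common side. Up to $A$, it then lies in the union $\langle a_b\rangle\Hyp$ of four half-planes along $\ell_b$. By Lemma \ref{commute}, the translation $t_b$ acts on this union compatibly with the norms. A power of it moves the crossing point to within a fixed distance of $o$, and we are in the first case.
\end{proof}

\subsection{The building}

\begin{Const}\label{building}
Let $R$ be large. For $b=1,2$ choose a wall of the tiling by $P$ which meets $\ell_b\cap\Hyp^+$ perpendicularly at distance at least $R$ from $o$. Let $\ell$ be the union of the two segments from $o$ to these walls. Consider the points of $\Hyp^+$ which are within distance $R$ of $\ell$ and lie on the same side of both walls as $o$. Let $Q$ be the intersection of all half-planes bounded by walls which contain this compact set. Only finitely many walls meet the set, so $Q$ is a compact right-angled polygon.

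Let $\tau_0,\dots,\tau_l\in W$ be the reflections in the sides of $Q$ outside $\ell$, in order, with the side of $\tau_0$ meeting $\ell_1$. We have $l\geq2$, and the sides of $\tau_1,\dots,\tau_{l-1}$ are at distance at least $R$ from $\ell$. Let $\Gamma$ be the abstract group generated by the cyclically ordered elements $a_1,\tau_0,\dots,\tau_l,a_2$, subject to $a_b^4=\tau_i^2=1$ and to the commutation of consecutive generators. Let $\Sigma$ be the quotient of $\Gamma\times Q$ by $(\gamma,z)\sim(\gamma g,z)$, where $g$ is a generator and $z$ lies on its side.
\end{Const}

The space $\Sigma$ is a right-angled hyperbolic building. It is a proper, geodesically complete $\mathrm{CAT}(-1)$ space on which $\Gamma$ acts properly with quotient $Q$ (see \cite{Bourdon} and \cite[Chapter II.12]{BH}). Since $\tau_0\in\langle r_2,s_1\rangle$ and $\tau_l\in\langle r_1,s_2\rangle$, Lemma \ref{commute} provides an integral affine action of $\Gamma$ in dimension $15$. The norms on $Q$ extend equivariantly to $\Sigma$.

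\begin{prop}\label{positive}
For $R$ sufficiently large, the action of $\Gamma$ is positive.
\end{prop}

\begin{proof}
Consider a geodesic segment of length $R/4$ in $\Sigma$. If it avoids $\Gamma\ell$, it lies in a translate of $\langle\tau_0,\dots,\tau_l\rangle Q$, which develops into $\Hyp$. Otherwise we may assume that it meets $\ell$, say on $\ell_1$. Its image in $Q$ then meets, apart from the side of $a_1$, at most one further side, namely that of $a_2$ or that of $\tau_0$. So the segment lies in the interior of $AQ$ or of $\langle a_1,\tau_0\rangle Q$. Both sets embed in $\Sigma_\infty$ compatibly with the norms. In every case, the norms along the segment are, up to an element of $\Gamma$, those along a geodesic segment of $\Sigma_\infty$.

By Lemmas \ref{model} and \ref{localglobal}, for large $R$ the families along all lines of $\Sigma$ are therefore adapted, with constants independent of $R$. Furthermore, a segment of length $R/4$ consists of at most three pieces on each of which the norms are, up to $\Gamma$, those along a geodesic of $\Hyp$. The action of $W$ is positive. So by Lemma \ref{normalform}(2) the drift over the segment is at least $\delta R/4-C$, with $\delta>0$ and $C$ independent of $R$. This is at least $1$ for large $R$.
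\end{proof}

\begin{proof}[Proof of Theorems \ref{thm2} and \ref{thm3}]
The groups $W$ and $\Gamma$ are graph products of finite groups, hence residually finite \cite{HW}. Their actions in dimensions $7$ and $15$ are of Schottky type by Propositions \ref{drift}, \ref{positive} and \ref{criterion}. Proposition \ref{mumford} gives Theorem \ref{thm3}, and it gives Mumford varieties homotopy equivalent to $\Aff/\Gamma_0$. This space is aspherical with fundamental group $\Gamma_0$, so it is homotopy equivalent to $\Hyp/\Gamma_0$ resp.~$\Sigma/\Gamma_0$.
\end{proof}

\section{Fundamental groups of smooth proper spaces}\label{s5}

It remains to realize a given group by a quotient of $\Sigma$, and then to remove the fixed points on the analytic side. We keep $\Gamma$, $Q$ and $\Sigma$ as in Proposition \ref{positive}. They do not depend on the group $G$.

\begin{prop}\label{telescopic}
For every finitely presented group $G$ there is a subgroup $\Gamma_G\subset\Gamma$ of finite index such that the topological space $\Sigma/\Gamma_G$ has fundamental group $G$.
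\end{prop}

\begin{proof}
Choose a closed connected piecewise linear $4$-manifold with fundamental group $G$, and triangulate it. Let $\mathcal C$ be the set of $4$-simplices of the barycentric subdivision. Passing to the neighbour opposite to the vertex of a given type defines fixed point free involutions $c_0,\dots,c_4$ of $\mathcal C$, which generate a transitive group. The $2$-skeleton $D$ of the dual cell complex has vertex set $\mathcal C$, one edge for each orbit of each $c_i$, and one $2$-cell for each orbit of each $\langle c_i,c_j\rangle$ with $i<j$. We have $\pi_1(D)\simeq G$.

Put $(x_0,x_1,x_2,x_3)=(c_0,c_1,c_2,c_3)$ and $(y_0,y_1,y_2,y_3)=(c_0,c_1,c_2,c_4)$. On $\mathcal F=\mathcal C\times\Z/4\times\Z/4$ define
\begin{align*}
a_1(c,\mu,\mu')&=(c,\mu,\mu'+1),&\tau_0(c,\mu,\mu')&=(x_\mu c,\mu,\mu'),\\
a_2(c,\mu,\mu')&=(c,\mu+1,\mu'),&\tau_l(c,\mu,\mu')&=(y_{\mu'}c,\mu,\mu').
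\end{align*}
These permutations satisfy the relations of $\Gamma$ which involve only them. We define $\tau_1,\dots,\tau_{l-1}$ separately on each orbit $O$ of $\langle\tau_0,\tau_l\rangle$. Let $M_O$ be the surface obtained by gluing the polygons $O\times Q$ along the sides of $\tau_0,\dots,\tau_l$ according to these permutations. The copies of $\ell$ form a boundary circle of $M_O$.

If $\mu'<\mu\leq2$ on $O$, let $\tau_1,\dots,\tau_{l-1}$ act trivially. Then $M_O$ is an annulus and retracts onto that circle.

Otherwise identify $O$ with $\Z/2n$ so that $\tau_0(e)=1-e$ and $\tau_l(e)=-1-e$. Let $\tau_1$ exchange $2e$ and $2e+1$ for all $e$, and put $\tau_2=\dots=\tau_l$. Then $\tau_1$ commutes with $\tau_0$ and with $\tau_l$. The orbits of $\langle\tau_0,\tau_1\rangle$ and of $\langle\tau_1,\tau_l\rangle$ correspond to those of $e\mapsto-e$ and of $e\mapsto-1-e$ on $\Z/n$. These two involutions have two fixed points in total, hence $n+1$ orbits in total. No $\tau_i$ has a fixed point, so $M_O$ is connected with a single boundary circle. Counting faces, interior edges and interior vertices gives
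\[
\chi(M_O)=2n-n(l+1)+(n+1)+n(l-2)=1 .
\]
So $M_O$ is a disc.

We have defined a transitive action of $\Gamma$ on $\mathcal F$. Let $\Gamma_G$ be a stabilizer. The space $\Sigma/\Gamma_G$ is glued from $\mathcal F\times Q$. In it, the copies of $\ell$ form a graph with vertex set $\mathcal C$ and one edge for each orbit of each $x_\mu$ and each $y_{\mu'}$, and the surfaces $M_O$ are attached to this graph. Retract the annuli. The discs with $\mu=\mu'\leq2$ are bigons between the two copies of an edge of $D$, and we collapse each of them to an edge. The remaining discs correspond exactly to the orbits of the ten groups $\langle c_i,c_j\rangle$. Hence $\Sigma/\Gamma_G$ is homotopy equivalent to $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The walls of the tiling by $P$ can be given two colours so that perpendicular walls have different colours. So the sides of $Q$ alternate in colour. Define $\varphi\colon\Gamma\to A$ by $a_b\mapsto a_b$, sending $\tau_i$ to $a_b^2$ if its side has the colour of $\ell_b$. This homomorphism is injective on vertex stabilizers. Every finite subgroup of $\Gamma$ fixes a vertex of $\Sigma$, so $\varphi$ is injective on finite subgroups.

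Choose an ordinary curve of genus $2$ over the residue field of $K$. In every characteristic it has a connected \'etale Galois cover with group $A\simeq(\Z/4)^2$. Lift the curve to $K^\circ$; the cover lifts with it. We obtain a connected smooth proper formal curve $\mathcal Z$ with a free action of $A$. Let $\Gamma$ act on it through $\varphi$, and put $Z=\mathcal Z_\eta$.

Let $Y$ and $\Gamma_0$ be as in Proposition \ref{mumford}. The stabilizer of a geometric point of $Y$ is finite and therefore acts freely on $Z$. So $\Gamma$ acts freely on the geometric points of $Y\times Z$. Put $\Gamma_1=\Gamma_G\cap\Gamma_0\cap\ker\varphi$ and
\[
X_G=(Y\times Z)/\Gamma_G=\big((Y/\Gamma_1)\times Z\big)\big/(\Gamma_G/\Gamma_1).
\]
This is the quotient of a smooth proper space by a free action of a finite group. Hence $X_G$ is smooth and proper of dimension $16$. The space $(Y/\Gamma_1)\times Z$ is a finite \'etale cover of $X_G$. For two groups $G$, the intersection of the two subgroups $\Gamma_1$ gives a common finite \'etale cover.

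By Proposition \ref{mumford}(2), $X_G$ is homotopy equivalent to $\Aff/\Gamma_G$. The group $\Gamma$ acts properly on both $\Aff$ and $\Sigma$, and in both spaces the fixed sets of finite subgroups are non-empty and convex. So both are classifying spaces for proper actions of $\Gamma$, and they are equivariantly homotopy equivalent. Thus $X_G$ is homotopy equivalent to the finite $2$-complex $\Sigma/\Gamma_G$, whose fundamental group is $G$ by Proposition \ref{telescopic}.
\end{proof}

\end{document}
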